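# Uniform hydrodynamic limit of the inelastic Boltzmann equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the compressible Euler equations of granular gas dynamics from the Boltzmann equation for inelastic hard spheres. For smooth flows of any amplitude the error is $O(\varepsilon+1-e)$, with no relation imposed between the Knudsen number $\varepsilon$ and the restitution coefficient $e$. The obstacles are the non-Gaussian tail of a cooling gas and an instability that rules out uniform stability bounds in the natural norm. We handle the first with a fat-tailed weight, and the second by dividing the parameter domain and pairing estimates that lose a power of $(1-e)/\varepsilon$ with estimates that gain one. In particular, for fixed $e<1$ close to $1$, the solution converges at rate $O(\varepsilon)$ to three-dimensional pressureless gas dynamics.

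## 1 Introduction

Consider the Boltzmann equation for a freely cooling granular gas,
$$\partial_tf+v\cdot\nabla_xf=\frac1\varepsilon Q(f,f),\qquad f(0)=f_{in},\qquad (x,v)\in\mathbb T^3\times\mathbb R^3. \tag{1.1}$$
With $z=v-v_*$, $\omega\in\mathbb S^2$ and $e\in(0,1]$, the outgoing velocities are
$$v'=v-\tfrac{1+e}2(z\cdot\omega)\omega,\qquad v_*'=v_*+\tfrac{1+e}2(z\cdot\omega)\omega.$$
The symmetric bilinear operator $Q=Q_e$ is defined by
$$\int Q(g_1,g_2)\phi\,dv=\frac12\int g_1(v)g_2(v_*)(\phi'+\phi_*'-\phi-\phi_*)\,d\mathsf b,\qquad d\mathsf b=\frac{|z\cdot\omega|}{2\pi}\,d\omega\,dv\,dv_*.$$
Thus $Q(f,f)=Q^+(f,f)-\nu[f]f$ with $\nu[f]=|\cdot|*f$. Mass and momentum are conserved, while
$$\int Q(f,f)\frac{|v|^2}2\,dv=-\mu\Gamma(f),\qquad \mu=1-e^2,\qquad \Gamma(f)=\frac1{16}\iint|z|^3ff_*\,dv\,dv_*. \tag{1.2}$$
Throughout, we write
$$\delta=\varepsilon+\mu,\qquad \lambda=\frac\mu\varepsilon,\qquad \sigma(t)=\frac1{1+\lambda t}.$$

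When $\delta$ is small, $f$ is formally close to a Maxwellian $M_{\rho,u,\Theta}=\rho(2\pi\Theta)^{-3/2}\exp(-|v-u|^2/2\Theta)$ whose parameters solve the granular Euler system
$$\begin{cases}\partial_t\rho+\operatorname{div}(\rho u)=0,\\ \partial_tu+u\cdot\nabla u+\rho^{-1}\nabla(\rho\Theta)=0,\\ \partial_t\Theta+u\cdot\nabla\Theta+\frac23\Theta\operatorname{div}u=-2c_0\lambda\rho\,\Theta^{3/2},\qquad c_0=\frac2{3\sqrt\pi}.\end{cases} \tag{1.3}$$
For homogeneous states this gives Haff's law $\Theta\sim\sigma^2$ [11]. If $e<1$ is fixed, then $\lambda\to\infty$ as $\varepsilon\to0$, and one expects the pressureless system
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tu+u\cdot\nabla u=0. \tag{1.4}$$
Formal derivations can be found in [16, 18]. The problem of justifying them is discussed in the surveys [5, 20].

For $e=1$, the smooth Euler limit goes back to Caflisch [4]. Much less is known for $e<1$, where there is no H-theorem. Mischler and Mouhot [15] proved the stability of the homogeneous cooling state for $e$ near $1$. Inhomogeneous solutions have been constructed near vacuum [1] and, with a heat bath, near homogeneous states [19].

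Two hydrodynamic limits are closest to ours. Alonso, Lods and Tristani [3] consider $O(\varepsilon)$ fluctuations of the homogeneous cooling state with $1-e=O(\varepsilon^2)$, and obtain a modified incompressible Navier–Stokes–Fourier system. Jabin and Rey [12] obtain pressureless gas dynamics in one dimension of space and velocity. To our knowledge, neither (1.3) with $\lambda>0$ nor (1.4) has been derived from (1.1) in three dimensions.

The goal of this paper is to derive both, with one estimate that is uniform in $\lambda$. The usual combination of consistency and stability does not give this. Indeed, a shear flow $u=(u_1(x_2),0,0)$ with constant density is unchanged by (1.3), while the thermal speed decays like $\sigma$. Measured in units of the thermal speed, a perturbation can therefore grow by a factor of order $\lambda$. This shear mode underlies the clustering instability of granular gases [8].

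Our strategy comes from the work of Sun and Wang [17] on a numerical scheme for the Lévy–Fokker–Planck equation. They treat a fat tail by a weight containing a small parameter, and they divide a two-parameter domain into regimes. They also accept bounds containing negative powers of a small parameter, provided the final product has a positive power. We apply these ideas with the inelasticity $\mu$ in place of their time step.

Fix smooth data $(\rho_{in},u_{in},\Theta_{in})$ with $\rho_{in},\Theta_{in}>0$, and let $M_{in}$ be their Maxwellian. Denote by $(\rho^\lambda,u^\lambda,\Theta^\lambda)$ the smooth solution of (1.3) with positive density and temperature, and by $T_\lambda$ its lifespan. Denote by $(\rho^\infty,u^\infty)$ the smooth solution of (1.4). Its lifespan $T_\infty$ is the first time at which $\det(I+t\nabla u_{in})$ vanishes. Along $x_t=x+tu_{in}(x)$, define the local Haff temperature $\Theta^H$ by
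$$\frac{(\rho^\infty)^{1/3}}{\sqrt{\Theta^H}}(t,x_t)=\frac{\rho_{in}^{1/3}}{\sqrt{\Theta_{in}}}(x)+c_0\lambda\int_0^t\rho^\infty(s,x_s)^{4/3}\,ds. \tag{1.5}$$
We assume that $f_{in}\ge0$ has the same density, velocity and temperature as $M_{in}$, and that
$$\|M_{in}^{-1/2}\partial_{x,v}^\gamma(f_{in}-M_{in})\|_{L^2}\le C_\gamma\delta\quad\text{for every }\gamma. \tag{1.6}$$
The choice $f_{in}=M_{in}$ is allowed.

**Main Theorem.** *Let $\mathcal I\subset[0,\infty]$ be closed, let $0<T<T_\lambda$ for every $\lambda\in\mathcal I$, and let $N\ge2$. There exist $\delta_0,C>0$ with the following properties. Whenever $\delta\le\delta_0$ and $\lambda\in\mathcal I$, equation (1.1) has a nonnegative classical solution on $[0,T]$. Let $(\rho,u,\Theta)$ be its density, velocity and temperature.*

*(a) For $0\le t\le T$,*
$$\|\rho-\rho^\lambda\|_{H^N}+\frac{\|u-u^\lambda\|_{H^N}}{\sigma}+\frac{\|\Theta-\Theta^\lambda\|_{H^N}}{\sigma^2}+\|f-M_{\rho^\lambda,u^\lambda,\Theta^\lambda}\|_{L^\infty_xL^1_v}\le C\delta. \tag{1.7}$$

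*(b) If $\infty\in\mathcal I$, there is $\lambda_0$ such that, for $\lambda\ge\lambda_0$ and $0\le t\le T$,*
$$\|\rho-\rho^\infty\|_{H^N}+\|u-u^\infty\|_{H^N}\le\frac C\lambda,\qquad \Big\|\frac\Theta{\Theta^H}-1\Big\|_{H^N}\le C\Big(\delta+\frac1\lambda\Big). \tag{1.8}$$

In particular, fix $T<T_\infty$ and $e$ with $0<1-e^2<\delta_0$. For small $\varepsilon$, Theorem 2 below gives
$$\|\rho-\rho^\infty\|_{L^\infty}\le\frac{C\varepsilon}{\mu},\qquad \Big(\int|v-u^\infty|^2f\,dv\Big)^{1/2}\asymp\frac{\varepsilon}{\varepsilon+\mu t}.$$
Hence, for $t>0$, $f$ converges to the monokinetic distribution with density $\rho^\infty$ and velocity $u^\infty$, and the rate $\varepsilon$ is sharp.

**Remark 1.** The choice $\mathcal I=[0,\infty]$ is admissible for some $T>0$, by the local theory of (1.3) and Theorem 2. The threshold $\delta_0$ depends on the data, $\mathcal I$, $T$ and $N$. We do not treat $e$ far from $1$, or times after the fluid solution becomes singular.

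The proof distinguishes two regimes.

- In Regime I, $\lambda$ is bounded. A weighted energy estimate controls the kinetic part of $f$, and hyperbolic stability controls its moments.
- In Regime II, $\lambda$ is large, and the same estimates lose a power of $\lambda$. The key point is that this power does not depend on the number of derivatives. A second estimate, along the pressureless flow, loses derivatives but gains $\lambda^{-1}$. Together they give a uniform bound.

Allowing the top derivatives to grow at a rate independent of their number is a device also used in general relativity [7].

Section 2 introduces the rescaled equation and the weight. Section 3 collects the collision estimates, and Section 4 gives local well-posedness. The main theorem is proved in Section 5.

## 2 Rescaling and the weighted norm

Let $\bar u$ be a smooth solution of $\partial_t\bar u+\bar u\cdot\nabla\bar u=0$ on $[0,T]$. It will be $0$ in Regime I and $u^\infty$ in Regime II. Set
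$$f=\sigma^{-3}F(t,x,\xi),\qquad \xi=\frac{v-\bar u}\sigma,\qquad \bar D=\partial_t+\bar u\cdot\nabla_x.$$
Since $\dot\sigma=-\lambda\sigma^2$, equation (1.1) becomes
$$\mathcal TF:=\bar DF+\sigma\xi\cdot\nabla_xF+\mathcal BF=\kappa Q(F,F),\qquad \kappa=\frac\sigma\varepsilon, \tag{2.1}$$
where $\mathcal BF=-(\xi\cdot\nabla\bar u)\cdot\nabla_\xi F+\lambda\sigma\nabla_\xi\cdot(\xi F)$. Put $r=\kappa\delta=(1+\lambda)\sigma$ and $\Lambda(t)=\int_0^tr$. Then
$$\sigma\le r,\qquad \kappa\mu=\lambda\sigma\le r,\qquad r\ge\frac1{1+T},\qquad \exp\Lambda\le\frac{\exp T}\sigma. \tag{2.2}$$

We use the macro-micro decomposition of [13]. Let $\psi=(1,\xi,|\xi|^2/2)$ and $U=\int\psi F\,d\xi$, and write
$$F=M+g,$$
where $M=M(U)$ is the Maxwellian with moments $U$. Its parameters $V=(\rho,w,\theta)$ satisfy $u=\bar u+\sigma w$ and $\Theta=\sigma^2\theta$. The function $g$ is *microscopic*, meaning $\int\psi g\,d\xi=0$. All its $(x,\xi)$-derivatives are microscopic too, because the span of $\psi$ is closed under differentiation.

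The moments of (2.1) give
$$\bar DU+\sigma\operatorname{div}J=rZ,\qquad J=\int\xi\otimes\psi\,F\,d\xi,\qquad rZ=\int\psi\big(\kappa Q(F,F)-\mathcal BF\big)d\xi. \tag{2.3}$$
In terms of $V$, they read
$$\begin{aligned}\bar D\rho+\sigma\operatorname{div}(\rho w)&=-\rho\operatorname{div}\bar u,\\ \bar Dw+\sigma\big(w\cdot\nabla w+\rho^{-1}\nabla(\rho\theta)\big)&=\lambda\sigma w-w\cdot\nabla\bar u+R_w,\\ \bar D\theta+\sigma\big(w\cdot\nabla\theta+\tfrac23\theta\operatorname{div}w\big)&=2\lambda\sigma\theta(1-c_0\rho\sqrt\theta)-\tfrac23\theta\operatorname{div}\bar u+R_\theta.\end{aligned} \tag{2.4}$$
Here, with $\mathbb A=\int\xi\otimes\xi\,g\,d\xi$ and $q=\frac12\int(\xi-w)|\xi-w|^2g\,d\xi$,
$$R_w=-\frac\sigma\rho\operatorname{div}\mathbb A,\qquad R_\theta=-\frac2{3\rho}\Big[\mathbb A:\nabla u+\sigma\operatorname{div}q+\lambda\sigma\big(\Gamma(F)-\Gamma(M)\big)\Big].$$
Without $R_w$ and $R_\theta$, system (2.4) is (1.3) in the new variables. We denote its solution by $V^\lambda$.

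In each regime we will choose a smooth reference state $\bar V=(\bar\rho,\bar w,\bar\theta)$ with $\bar V(0)=V(0)$. It will be bounded in every $H^n$, with $\bar\rho$ and $\bar\theta$ bounded below, uniformly in $t$ and $\lambda$. Fix a compact box $\mathcal K\subset\{\rho>0,\ \theta>0\}$ containing a uniform neighborhood of its values. We work at two levels of regularity, a large integer $j\ge12$ and $m=2j-8$.

*Convention on constants.* The constants $a$ and $c$ depend only on $\mathcal K$, $T$ and $\|\nabla\bar u\|_{L^\infty}$. In particular, they **do not depend on $j$**. The constant $C$, and the required smallness of $\delta$, may also depend on $j$, on the bounds for $\bar u$ and $\bar V$, and on (1.6). Constants may change between lines, and depend on $\varepsilon$ or $e$ only when written $C_\varepsilon$.

Let $\chi=\langle\xi\rangle^{-2k}$, where $k=k(\mathcal K)\ge6$ is fixed in Lemma 2. Our weight is a Maxwellian with a small fat tail:
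$$W=M+\delta\chi.$$
For $\Phi\in\{M,\chi,W\}$ and fixed $(t,x)$, put
$$(g,h)_\Phi=\int\frac{gh}\Phi\,d\xi,\qquad |h|_\Phi^2=(h,h)_\Phi,\qquad |h|_{\Phi,\nu}=|\langle\xi\rangle^{1/2}h|_\Phi.$$
Given $h$, set $h^M=Mh/W$ and $h^\chi=\chi h/W$. Then
$$h=h^M+\delta h^\chi,\qquad (\cdot,h)_W=(\cdot,h^M)_M=(\cdot,h^\chi)_\chi,\qquad |h|_W^2=|h^M|_M^2+\delta|h^\chi|_\chi^2, \tag{2.5}$$
and the last identity also holds with the subscript $\nu$. So $W$ encodes in a single norm a Gaussian–polynomial splitting of the kind used in [4, 10].

We have $|h|_\chi\le a|h|_W\le a|h|_M$. With $\ell=\log(1/\delta)$, we also have
$$\langle\xi\rangle^{2i}M\le a\ell^iW,\qquad i=1,2. \tag{2.6}$$
Indeed, this is clear when $\langle\xi\rangle^2$ is at most a large multiple of $\ell$, and otherwise $M\le a\delta\exp(-c|\xi|^2)$.

Finally, $\|h\|$ and $\|h\|_\nu$ denote the $L^2_x$ norms of $|h|_W$ and $|h|_{W,\nu}$. With $\partial^\gamma=\partial_x^\alpha\partial_\xi^\beta$, define
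$$E_n=\sum_{|\gamma|\le n}\|\partial^\gamma g\|^2,\qquad D_n=\sum_{|\gamma|\le n}\|\partial^\gamma g\|_\nu^2,\qquad X_n=\|\langle\xi\rangle^kF\|_{H^n_xL^2_\xi}.$$

## 3 Three technical lemmas

In this section $M$ is any Maxwellian with parameters in $\mathcal K$, and $e\ge1/2$.

Let $\tilde v$ denote either $v'$ or $v_*'$. Under the probability measure $|z\cdot\omega|\,d\omega/(2\pi|z|)$, the vector $\tilde v-v_*$ is uniformly distributed on the sphere with center $s_1z$ and radius $s_2|z|$, where
$$s_2=\tfrac{1+e}4,\qquad s_1\in\{s_2,\,1-s_2\}.$$
Write $\mathbb E$ for the corresponding average and set $\varrho=|\tilde v-v_*|/|z|$. For fixed $v_*$ and $i\ge0$, we claim that
$$\big\|\mathbb E[\varrho^i\phi(\tilde v)]\big\|_{L^2_v}\le\frac8{i+1/2}\|\phi\|_{L^2}. \tag{3.1}$$
Conditionally on $\varrho$, the operator is an average over circles of $\mathbb S^2$ composed with a dilation by $\varrho$, so its norm is at most $\varrho^{i-3/2}$. Moreover, $\varrho^2$ is uniformly distributed on a subinterval of $[0,1]$ of length $4s_1s_2\ge1/4$. Integration gives (3.1). This is a version of the Young inequalities in [2].

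**Lemma 1** (Bilinear estimates). *Let $B_\Phi=B_\Phi(g_1,g_2)=|g_1|_\Phi|g_2|_{\Phi,\nu}+|g_1|_{\Phi,\nu}|g_2|_\Phi$.*

*1) For $\Phi\in\{M,\chi,W\}$, we have $|(Q(g_1,g_2),h)_\Phi|\le aB_\Phi|h|_{\Phi,\nu}$. The gain and loss terms satisfy this bound separately.*

*2) For $p\in\operatorname{span}\psi$, with $|p|$ the norm of its coefficients, $|(Q(g_1,g_2),pM)_W|\le a\delta^{1/2}B_W|p|$.*

*Proof.* 1) The loss terms are bounded using $|\nu[g_i]|\le a\langle v\rangle|g_i|_\chi$.

For the gain term with $\Phi=M$, we argue as in [9]. Collisions do not increase the energy, so $MM_*\le M'M_*'$. Hence
$$\int|g_1||g_{2*}|\frac{|h'|}{M'}\,d\mathsf b\le\Big(\int\frac{g_1^2g_{2*}^2}{MM_*}\,d\mathsf b\Big)^{1/2}\Big(\int M_*'\frac{(h')^2}{M'}\,d\mathsf b\Big)^{1/2}.$$
The first factor is at most $aB_M$. In the second, the change of variables $(v,v_*)\mapsto(v',v_*')$ multiplies $d\mathsf b$ by $1/e^2$, which gives the bound $a|h|_{M,\nu}$. The term with $v_*'$ is symmetric.

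For $\Phi=\chi$, write $\hat h=\langle\cdot\rangle^{k+1/2}|h|$. By symmetry we may restrict to $|v_*|\le|v|$. There $|z|\le2\langle v\rangle$ and $\langle\tilde v\rangle\le\sqrt2\langle v\rangle$, so
$$|z|\,|g_1(v)|\,|h(\tilde v)|/\chi(\tilde v)\le a\,\hat g_1(v)\hat h(\tilde v).$$
By (3.1) with $i=0$, the integral is at most $a\|g_2\|_{L^1}|g_1|_{\chi,\nu}|h|_{\chi,\nu}$.

For $\Phi=W$, decompose
$$Q(g_1,g_2)=Q(g_1^M,g_2^M)+\delta Q(g_1^\chi,g_2)+\delta Q(g_1^M,g_2^\chi).$$
Pair the first term with $h^M$ and the other two with $h^\chi$. By (2.5), each of $g_i^\chi$ and $h^\chi$ costs $\delta^{-1/2}$, and the prefactor $\delta$ compensates for both.

2) Write $pM=pW-\delta p\chi$. The conservation laws and the polarized form of (1.2) give
$$|(Q(g_1,g_2),pW)_W|\le a\mu|g_1|_\chi|g_2|_\chi|p|.$$
For the other part, use 1) and $|\delta p\chi|_{W,\nu}^2\le\delta\int\langle\xi\rangle p^2\chi\,d\xi$. ∎

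Write the linearized operator as
$$Lh=L_eh=2Q(M,h)=-\nu[M]h+Kh,\qquad Kh=2Q^+(M,h)-\nu[h]M.$$
There is $\nu_0=\nu_0(\mathcal K)>0$ with $\nu[M]\ge\nu_0\langle\xi\rangle$. The next bound is of Povzner type; compare [10].

**Lemma 2** (Tail estimate). *If $k$ is large enough, depending only on $\mathcal K$, then*
$$|(Kg,h)_\chi|\le\Big(\frac{\nu_0}8|g|_{\chi,\nu}+a|g|_\chi\Big)|h|_{\chi,\nu}.$$

*Proof.* The term $\nu[g]M$ contributes at most $a|g|_\chi|h|_\chi$. Each of the two gain terms is bounded by
$$2\iint\langle v_*\rangle M_*\,\hat g(v)\,\mathbb E\Big[\Big(\frac{\langle\tilde v\rangle}{\langle v\rangle}\Big)^{k-1/2}\hat h(\tilde v)\Big]dv\,dv_*.$$
Since $\langle\tilde v\rangle\le\varrho\langle v\rangle+3\langle v_*\rangle$, we have
$$\big(\langle\tilde v\rangle/\langle v\rangle\big)^{k-1/2}\le2\varrho^{k-1/2}+C_k\big(\langle v_*\rangle/\langle v\rangle\big)^{k-1/2}.$$
By (3.1), the first part contributes at most $32k^{-1}\|\langle\cdot\rangle M\|_{L^1}|g|_{\chi,\nu}|h|_{\chi,\nu}$, and the second at most $C_k|g|_\chi|h|_{\chi,\nu}$. Now choose $k$ large. ∎

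We recall the spectral gap for elastic hard spheres [6, Chapter 7]. If $\Pi$ is the $(\cdot,\cdot)_M$-orthogonal projection onto $M\operatorname{span}\psi$, then
$$(L_1h,h)_M\le-c|h-\Pi h|_{M,\nu}^2. \tag{3.2}$$
We also need continuity at $e=1$. Related statements appear in [15], and the appendix contains a direct proof.

**Proposition 1.** *As $e\to1$, $|((L_e-L_1)h,h)_M|\le o(1)|h|_{M,\nu}^2$, uniformly over $h$ and $\mathcal K$.*

**Lemma 3** (Coercivity). *If $\delta$ is small and $h$ is microscopic, then $(Lh,h)_W\le-c|h|_{W,\nu}^2$.*

*Proof.* By (2.5),
$$(Lh,h)_W=(Lh^M,h^M)_M+\delta(Lh^\chi,h^\chi)_\chi.$$
Since $\int\psi h^M=-\delta\int\psi h^\chi$, we have $|\Pi h^M|_{M,\nu}^2\le a\delta|h|_W^2$. So (3.2) and Proposition 1 give
$$(Lh^M,h^M)_M\le-c|h^M|_{M,\nu}^2+a\delta|h|_W^2.$$
By Lemma 2, for a large radius $R$ depending only on $\mathcal K$,
$$(Lh^\chi,h^\chi)_\chi\le-\frac{\nu_0}2|h^\chi|_{\chi,\nu}^2+a\int_{|\xi|\le R}(h^\chi)^2\,d\xi\le-\frac{\nu_0}2|h^\chi|_{\chi,\nu}^2+a|h^M|_M^2.$$
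Adding these bounds yields $(Lh,h)_W\le-(c-a\delta)|h|_{W,\nu}^2$. ∎

Lastly, we record how far $M$ is from being an equilibrium. The strong form of $Q$ gives
$$Q(M,M)=M\iint\frac{|z\cdot\omega|}{2\pi}M_*\Big[\frac1{e^2}\exp\Big(-\frac{\mu(z\cdot\omega)^2}{4e^2\theta}\Big)-1\Big]d\omega\,dv_*. \tag{3.3}$$
Each $(U,\xi)$-derivative of $M$, and of $Q(M,M)/\mu$, is therefore bounded by a polynomial times $M$. Since $W\ge M$, these derivatives are bounded in $|\cdot|_{W,\nu}$ uniformly in $\delta$.

## 4 Well-posedness

Let $\mathcal H^n$ be the space of functions $h$ with $\langle\xi\rangle^k\partial^\gamma h\in L^2_{x,\xi}$ for $|\gamma|\le n$. Define $\mathcal H^n_\nu$ in the same way with $k+1/2$. Let $\bar M$ be the Maxwellian of $\bar V$.

**Lemma 4.** *There is $\eta_1>0$, independent of $\varepsilon$ and $e$, such that the following holds for small $\delta$. Suppose that $0\le F(t_0)\in\mathcal H^m$ and $\|F(t_0)-\bar M(t_0)\|_{\mathcal H^j}\le\eta_1$. Then (2.1) has a unique solution in $C_t\mathcal H^m\cap L^2_t\mathcal H^m_\nu$ on $[t_0,t_0+\tau]\cap[0,T]$, and this solution is nonnegative. The time $\tau>0$ may depend on $\varepsilon$ and $e$, but not on $t_0$ or $F(t_0)$.*

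*Proof.* Start from $F^0=\bar M$ and solve, with the given data,
$$\mathcal TF^{i+1}+\kappa\nu[F^i]F^{i+1}=\kappa Q^+(F^i,F^i).$$
Integration along characteristics shows that $F^i\ge0$. Let $\bar K$ be the operator $K$ associated with $\bar M$. Then $h^i=F^i-\bar M$ satisfies
$$(\mathcal T+\kappa\nu[\bar M])h^{i+1}=\kappa\big(\bar Kh^i+Q^+(h^i,h^i)-\nu[h^i]h^{i+1}\big)+\kappa Q(\bar M,\bar M)-\mathcal T\bar M.$$

We estimate this equation in $\mathcal H^n$ for $n\in\{j,m\}$, giving $\partial^\gamma h$ the weight $A^{-|\gamma|}$ in the squared norm. Commutators with $\nu[\bar M]$ and $\bar K$ contain fewer derivatives of $h$, so their coefficients are as small as we wish when $A$ is large. The commutators with $\mathcal T$, and its action on $\chi$, contribute at most $C\delta\kappa\|h^{i+1}\|_{\mathcal H^n_\nu}^2$. In each quadratic term, one factor has at most $m/2=j-4$ derivatives and can be placed in $L^\infty_x$.

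Define
$$Y_n(h)^2=\sup_t\Big(\|h(t)\|_{\mathcal H^n}^2+\nu_0\int_{t_0}^t\kappa\|h\|_{\mathcal H^n_\nu}^2\Big),\qquad Y_n^i=Y_n(h^i).$$
Lemmas 1 and 2 give
$$Y_n^{i+1}\le\|h(t_0)\|_{\mathcal H^n}+\big(\tfrac12+C_\varepsilon\sqrt\tau\big)Y_n^i+CY_j^i\big(Y_n^i+Y_n^{i+1}\big)+CY_n^iY_j^{i+1}+C_\varepsilon\sqrt\tau.$$
Take $\eta_1$ small, and then $\tau$ small. The case $n=j$ keeps $Y_j^i\le8\eta_1$. The case $n=m$ is then linear in $Y_m$ and bounds $Y_m^i$.

The same estimate for differences gives a contraction in $Y_j$, and hence existence and uniqueness. The limit is nonnegative and has finite $Y_m$. Its continuity in $\mathcal H^m$ follows from the energy identity for the transport operator. ∎

## 5 Error estimate

We use a continuity argument. Suppose that on $[0,t_*]\subset[0,T]$ the solution exists and satisfies
$$\|V-\bar V\|_{H^j}\le\eta,\qquad E_j\le\delta. \tag{H}$$
Here $\eta$ is fixed so small that, for small $\delta$, (H) implies $V\in\mathcal K$ and the hypothesis of Lemma 4. Initially $V=\bar V$, and $E_m\le C\delta^2$ by (1.6). If we show that (H) implies the same bounds with $\eta/2$ and $\delta/2$, then Lemma 4 extends the solution and (H) to $[0,T]$.

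We use the standard product and composition estimates in $H^n$ [14, Chapter 2]. Under (H), together with (1.2) and (2.2), they give $X_j\le C$ and $|Z|\le a$. They also give
$$\|(U,V,J,Z,\mathbb A,q)\|_{H^n}\le CX_n,\qquad X_n\le C\big(\|U\|_{H^n}+E_n^{1/2}\big),\qquad n\le m, \tag{5.1}$$
$$\|(\mathbb A,q,\Gamma(F)-\Gamma(M))\|_{H^n}\le CE_n^{1/2},\qquad 2\le n\le j. \tag{5.2}$$
By (2.6), $|\partial_x^\alpha W|\le C\ell^{|\alpha|}W$ for $|\alpha|\le2$. Applying $H^2_x\subset L^\infty_x$ to $W^{-1/2}\partial^\gamma g$, we obtain
$$\sup_x|\partial^\gamma g|_W^2\le C\ell^4E_{j-2},\qquad \sup_x|\partial^\gamma g|_{W,\nu}^2\le C\ell^4D_{j-2},\qquad |\gamma|\le j-4. \tag{5.3}$$

For pure $x$-derivatives of top order, the equation for $g$ loses a derivative. For these we use instead
$$G_\alpha=\partial_x^\alpha g+M'(U)\partial_x^\alpha U,\qquad |\alpha|=m.$$
Since $\int\psi G_\alpha\,d\xi=\partial_x^\alpha U$, we have $\|\partial_x^\alpha U\|_{L^2}\le a\|G_\alpha\|$. With $D_{-1}=0$, set
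$$\mathcal R_n=D_{n-1}+\ell^4\delta(D_n+D_{j-2})+\mathbf 1_{n\ge j-1}\,\ell^4D_{j-2}(X_n^2+E_n).$$

**Lemma 5** (Energy inequalities). *Assume (H), and let $\partial^\gamma=\partial_x^\alpha\partial_\xi^\beta$ with $|\gamma|=n\le m$.*

*1) If $|\alpha|\le m-1$, then*
$$\frac d{dt}\|\partial^\gamma g\|^2+c\kappa\|\partial^\gamma g\|_\nu^2\le C\kappa\mathcal R_n+\frac C\kappa\big(rX_{|\alpha|}+\sigma X_{|\alpha|+1}\big)^2.$$

*2) If $|\alpha|=m$, then*
$$\frac d{dt}\|G_\alpha\|^2+c\kappa\|\partial_x^\alpha g\|_\nu^2\le C\kappa\mathcal R_m+ar\|G_\alpha\|^2+CrX_{m-1}^2+C(X_m^2+E_m).$$

*Proof.* We first treat the weight and the nonlinear terms, which appear in both parts. The operator $\mathcal T$ can be written in divergence form in $(t,x,\xi)$. Hence
$$\frac d{dt}\|h\|^2=2\int(\mathcal Th,h)_W\,dx-\iint h^2\,\frac{\mathcal TW}{W^2}\,d\xi\,dx.$$
For the functions below, this identity is justified by truncation and mollification, using the regularity in Lemma 4. By (2.3),
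$$\mathcal TM=M'(U)\big(rZ-\sigma\operatorname{div}J+\sigma\xi\cdot\nabla U\big)+\mathcal BM. \tag{5.4}$$
Thus $|\mathcal TW|\le(ar+C)(\langle\xi\rangle^3M+\delta\chi)$. The coefficient of $r$ involves no derivative of $F$. For $h=\partial^\gamma g+pM$ with $p\in\operatorname{span}\psi$, inequality (2.6) gives
$$\iint h^2\frac{|\mathcal TW|}{W^2}\le C\kappa\delta\ell D_n+(ar+C)\|p\|_{L^2_x}^2. \tag{5.5}$$

Next, $Q$ commutes with translations in $x$ and $\xi$. So
$$\partial^\gamma\big(Lg+Q(g,g)\big)=L\partial^\gamma g+\mathcal C_\gamma,$$
where $\mathcal C_\gamma$ is a linear combination of terms $Q(\partial^{\gamma_1}g,\partial^{\gamma_2}g)$, and of terms $Q(\partial^{\gamma_1}M,\partial^{\gamma_2}g)$ with $\gamma_1\ne0$. In both cases $\gamma_1+\gamma_2=\gamma$. Each of these terms satisfies
$$\|B_W\|_{L^2_x}^2\le C\mathcal R_n. \tag{5.6}$$
There are three cases.

- If both factors are derivatives of $g$, one has order at most $j-4$. Then (5.3) gives the bound $C\ell^4(E_{j-2}D_n+D_{j-2}E_n)$, and $E_i\le\delta$ for $i\le j$.
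- If the first factor is $\partial^{\gamma_1}M$ with $|\gamma_1|\le j-2$, it is bounded in $L^\infty_x$. This gives $CD_{n-1}$.
- If it is $\partial^{\gamma_1}M$ with $|\gamma_1|\ge j-1$, then $n\ge j-1$ and $|\gamma_2|\le j-7$. Now (5.3) gives $C\ell^4D_{j-2}X_n^2$.

1) With $\mathcal S=\kappa Q(M,M)-\mathcal TM$, we have
$$\mathcal T\partial^\gamma g=\kappa(L\partial^\gamma g+\mathcal C_\gamma)+\partial^\gamma\mathcal S-[\partial^\gamma,\mathcal T]g.$$
The commutator has order at most $n$, and its coefficients are bounded by $Cr\langle\xi\rangle$. It therefore contributes at most $C\kappa\delta D_n$. In $\mathcal S$, the $\xi$-derivatives fall only on explicit Gaussian factors. So (3.3), (5.1) and (5.4) give
$$\|\partial^\gamma\mathcal S\|\le C(rX_{|\alpha|}+\sigma X_{|\alpha|+1}).$$
The claim follows from Lemma 3, Lemma 1, (5.5), (5.6) and Young's inequality.

2) Write $G_\alpha=\partial_x^\alpha F-N_\alpha$. Here $N_\alpha$ is a sum of terms $M^{(i)}(U)[\partial^{\alpha_1}U,\dots,\partial^{\alpha_i}U]$ with $i\ge2$, in which each $|\alpha_l|$ lies between $1$ and $m-1$. Then
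$$\mathcal TG_\alpha=\kappa(L\partial_x^\alpha g+\mathcal C_\alpha)+\kappa\partial_x^\alpha Q(M,M)-[\partial_x^\alpha,\mathcal T]F-\mathcal TN_\alpha.$$

Pair the first term with $G_\alpha=\partial_x^\alpha g+pM$, where $\|p\|_{L^2_x}\le a\|G_\alpha\|$. By Lemma 3, both parts of Lemma 1 and (5.6), the result is at most
$$-c\kappa\|\partial_x^\alpha g\|_\nu^2+a\kappa\delta^{1/2}\|\partial_x^\alpha g\|_\nu\|G_\alpha\|+C\kappa\mathcal R_m^{1/2}\big(\|\partial_x^\alpha g\|_\nu+\delta^{1/2}\|G_\alpha\|\big).$$
Since $\kappa\delta=r$, this is bounded by $-\frac c2\kappa\|\partial_x^\alpha g\|_\nu^2+ar\|G_\alpha\|^2+C\kappa\mathcal R_m$.

For the second term, (3.3) and the chain rule give
$$\kappa\|\partial_x^\alpha Q(M,M)\|\le ar\|G_\alpha\|+CrX_{m-1}.$$
The commutator $[\partial_x^\alpha,\mathcal T]$ involves only the terms of $\mathcal T$ that contain $\bar u$. It has order at most $m$, with coefficients bounded by $C\langle\xi\rangle$. Its contribution is thus at most $C(X_m^2+D_m)$, and $D_m\le C\kappa\delta D_m$ by (2.2).

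Finally, (2.3) and (5.1) give $\|\mathcal TN_\alpha\|\le C(rX_{m-1}+X_m)$, because at most one factor in each product has order above $j-2$. Young's inequality and (5.5) complete the proof. ∎

**Lemma 6** (Estimate of $g$ and of the top derivatives). *There is $a_1\ge1$, independent of $j$, such that if $j\ge8+4a_1$, $\delta$ is small and (H) holds, then*
$$E_{j-2}\le C\delta^2,\qquad X_m\le C\sigma^{-a_1},\qquad X_{j+2}\le C\sigma^{-1/2},\qquad E_j\le C\ell^4\delta^2.$$

*Proof.* Let $\mathcal G_n=\sum_{|\gamma|\le n}A^{-|\gamma|}\|\partial^\gamma g\|^2$, with $G_\alpha$ in place of $\partial_x^\alpha g$ when $|\alpha|=m$. We sum Lemma 5 with these weights, for $n\in\{j-2,j,m\}$. Taking $A$ large absorbs the first term of each $\mathcal R_i$ into the dissipation. Taking $\delta$ small then absorbs the second.

For $n=j-2$ the third term is absent, and $X_{j-1}\le C$. Hence
$$\mathcal G_{j-2}'+C^{-1}\kappa D_{j-2}\le C\kappa\delta^2. \tag{5.7}$$
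This gives $E_{j-2}\le C\delta^2$, and also
$$\int_0^t\kappa D_{j-2}\le C\delta(1+\Lambda). \tag{5.8}$$

For $n=m$, we have $X_m^2+E_m\le C(1+\mathcal G_m)$, and so
$$\mathcal G_m'\le ar\mathcal G_m+CrX_{m-1}^2+C\big(1+\delta r+\ell^4\kappa D_{j-2}\big)(1+\mathcal G_m).$$
By interpolation, $CX_{m-1}^2\le\mathcal G_m+C_1$ for some $C_1\ge1$. Once $C\delta\le1$, we obtain
$$\frac d{dt}\log(\mathcal G_m+C_1)\le(a+2)r+C+C\ell^4\kappa D_{j-2}.$$
By (5.8), the last term has integral at most $1+\Lambda$ for small $\delta$. Thus $\mathcal G_m\le C\sigma^{-(a+3)}$ by (2.2), and we take $a_1=(a+3)/2$.

Interpolating between $X_j$ and $X_m$ now gives
$$X_{j+2}\le C\sigma^{-2a_1/(j-8)}\le C\sigma^{-1/2}.$$
In particular, $\sigma X_{j+1}\le Cr$. For $n=j$ we therefore have
$$\mathcal G_j'+C^{-1}\kappa D_j\le C\kappa\ell^4D_{j-2}+C\kappa\delta^2.$$
Adding a large multiple of $\ell^4$ times (5.7) yields $E_j\le C\ell^4\delta^2$. ∎

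The last bound improves the second half of (H). For the first half, we begin with a direct estimate, which loses a power of $\sigma$.

**Lemma 7** (Non-uniform error estimate). *There is an integer $a_2\ge1$, independent of $j$, with the following property. In the setting of Lemma 6, suppose that $V^\lambda$ exists on $[0,t_*]$ and $\|V^\lambda-\bar V\|_{H^j}\le\eta$. Then*
$$\|V-V^\lambda\|_{H^{j-3}}\le C\delta\sigma^{-a_2}.$$

*Proof.* By (5.2) and Lemma 6, $\|(R_w,R_\theta)\|_{H^{j-3}}\le Cr\delta$. System (2.4) is symmetrized by
$$S_0(V)=\operatorname{diag}\big(\theta/\rho^2,\ I,\ 3/(2\theta)\big),\qquad |\bar DS_0(V)|\le ar+C.$$
In the equation for $d=V-V^\lambda$, the terms containing $\lambda\sigma$, other than $R_\theta$, have the form $\lambda\sigma\mathsf Md$. The matrix $\mathsf M$ satisfies $|\mathsf M|\le a$ and $\|\mathsf M\|_{W^{j-3,\infty}}\le C$. All other coefficients are bounded by $C$ in $W^{j-3,\infty}$.

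For $|\alpha|\le j-3$, the quantity $I_\alpha=\int S_0\partial^\alpha d\cdot\partial^\alpha d\,dx$ thus obeys
$$I_\alpha'\le arI_\alpha+C\|d\|_{H^{|\alpha|}}^2+Cr\|d\|_{H^{|\alpha|-1}}^2+Cr\delta^2,$$
where the third term is absent for $\alpha=0$. For $A$ large, $I=\sum A^{-|\alpha|}I_\alpha$ satisfies
$$I'\le\big((a+1)r+C\big)I+Cr\delta^2,\qquad I(0)=0.$$
Gronwall's inequality and (2.2) give the result. ∎

From now on we fix $j\ge\max\{8+4a_1,\ N+3+3a_2\}$.

### 5.1 Regime I: moderate cooling with $\lambda\le\lambda_0$

**Theorem 1** (Error estimate in Regime I). *Let $\mathcal I\subset[0,\infty)$ be compact, with $T<T_\lambda$ for all $\lambda\in\mathcal I$. If $\delta$ is small and $\lambda\in\mathcal I$, then the solution exists on $[0,T]$ and satisfies (1.7).*

*Proof.* Take $\bar u=0$ and $\bar V=V^\lambda$. Smooth solutions of symmetric hyperbolic systems depend continuously on parameters [14], so this reference state has the required uniform bounds.

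Here $\sigma$ is bounded below. Under (H), Lemmas 6 and 7 give $\|V\|_{H^{j+2}}\le C$ and $\|V-V^\lambda\|_{H^{j-3}}\le C\delta$. By interpolation, $\|V-\bar V\|_{H^j}\le C\delta^{2/5}$. This improves (H), which therefore holds on $[0,T]$.

The first three terms of (1.7) are controlled by $\|V-V^\lambda\|_{H^N}$. The rescaling preserves the $L^1$ norm in velocity. So the fourth term is at most $C\|V-V^\lambda\|_{L^\infty}+CE_2^{1/2}\le C\delta$. ∎

### 5.2 Regime II: fast cooling with $\lambda\ge\lambda_0$

Let $T<T_\infty$ and $\lambda\ge1$, and take $\bar u=u^\infty$. We will use
$$\sigma^{-1}\le(1+T)\lambda,\qquad t\sigma\le\lambda^{-1},\qquad \int_0^T\sigma^{3/2}\,dt\le2\lambda^{-1}. \tag{5.9}$$
Introduce $y=u-\bar u=\sigma w$ and $S=\Theta^{-1/2}=\theta^{-1/2}/\sigma$. Then (2.4) becomes
$$\bar Dy+y\cdot\nabla\bar u=-\sigma^2w\cdot\nabla w-\sigma^2\rho^{-1}\operatorname{div}(\rho\theta I+\mathbb A), \tag{5.10}$$
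$$\bar D\rho+\rho\operatorname{div}\bar u=-\operatorname{div}(\rho y), \tag{5.11}$$
$$\bar DS-\tfrac13S\operatorname{div}\bar u=c_0\lambda\rho-w\cdot\nabla\theta^{-1/2}+\tfrac13\theta^{-1/2}\operatorname{div}w-\tfrac12\sigma^{-1}\theta^{-3/2}R_\theta. \tag{5.12}$$
The left sides are linear transport operators with smooth coefficients independent of $\lambda$. For zero data, the $H^n$ norm of the solution is at most $C$ times the time integral of the $H^n$ norm of the source.

For the reference state, take $\bar\rho=\rho^\infty$ and solve
$$\bar D\bar S-\tfrac13\bar S\operatorname{div}\bar u=c_0\lambda\bar\rho,\qquad \bar S(0)=\Theta_{in}^{-1/2},\qquad \bar\theta:=(\sigma\bar S)^{-2},$$
$$\bar D\bar y+\bar y\cdot\nabla\bar u=-\sigma^2\bar\rho^{-1}\nabla(\bar\rho\bar\theta),\qquad \bar y(0)=0,\qquad \bar w:=\bar y/\sigma.$$
Integration along characteristics shows that $\bar S^{-2}=\Theta^H$. It also shows that $\bar S\asymp1+\lambda t$ and $\|\bar S\|_{H^n}\le C_n(1+\lambda t)$. Then (5.9) gives $\|\bar y\|_{H^n}\le C_n/\lambda$. So $\bar V$ has the required bounds, uniformly in $\lambda\ge1$.

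**Lemma 8** (Comparison with the pressureless flow in Regime II). *There are $\lambda_0\ge1$ and $\delta_0>0$ such that, for $\lambda\ge\lambda_0$ and $\delta\le\delta_0$, the solution exists and satisfies (H) on $[0,T]$. Moreover,*
$$\|y\|_{H^{j+1}}+\|\rho-\bar\rho\|_{H^{j-1}}\le\frac C\lambda,\qquad \|\theta-\bar\theta\|_{H^{j-3}}\le C\Big(\delta+\frac1\lambda\Big). \tag{5.13}$$

*Proof.* Assume (H) on $[0,t_*]$, and put $\epsilon_1=\lambda^{-1/2}+\ell^2\delta$.

By Lemma 6, the right side of (5.10) is bounded in $H^{j+1}$ by $C\sigma^2X_{j+2}\le C\sigma^{3/2}$. Hence $\|y\|_{H^{j+1}}\le C/\lambda$. Since $X_j\le C$ and $X_{j+1}\le C\lambda^{1/2}$, equation (5.11) gives
$$\|\rho-\bar\rho\|_{H^{j-1}}\le C\lambda^{-1},\qquad \|\rho-\bar\rho\|_{H^j}\le C\lambda^{-1/2}.$$

By (5.1) and (5.2), the source in the equation for $S-\bar S$ is bounded in $H^n$, for $2\le n\le j$, by
$$C\big(\lambda\|\rho-\bar\rho\|_{H^n}+X_{n+1}+\lambda E_n^{1/2}\big).$$
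Integrate in time, multiply by $\sigma$, and use $t\sigma\le1/\lambda$. The cases $n=j$ and $n=j-3$ give, respectively, $\|\theta-\bar\theta\|_{H^j}\le C\epsilon_1$ and the last bound in (5.13).

It remains to compare $w$ with $\bar w$. The matrix $\rho\theta I+\mathbb A-\bar\rho\bar\theta I$ is bounded by $C\epsilon_1$ in $H^j$ and by $C\sigma^{-1/2}$ in $H^{j+2}$. It is therefore bounded by $C\epsilon_1^{1/2}\sigma^{-1/4}$ in $H^{j+1}$. Also, $\sigma^2w\cdot\nabla w=y\cdot\nabla y$ is $O(\lambda^{-2})$ in $H^j$. Subtracting the equation for $\bar y$ from (5.10), we get
$$\|y-\bar y\|_{H^j}\le C\lambda^{-2}+C\epsilon_1^{1/2}\lambda^{-1}.$$
Dividing by $\sigma$ and using (5.9), we conclude that $\|V-\bar V\|_{H^j}\le C\epsilon_1^{1/2}$. This improves (H) when $\lambda_0$ is large and $\delta_0$ is small. ∎

**Theorem 2** (Error estimate in Regime II). *Let $T<T_\infty$, $\lambda\ge\lambda_0$ and $\delta\le\delta_0$. Then $T_\lambda>T$, and the solution satisfies (1.7) and (1.8) on $[0,T]$.*

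*Proof.* Estimate (1.8) follows from (5.13), because $\Theta/\Theta^H=\theta/\bar\theta$.

To construct $V^\lambda$, keep $\lambda$ fixed and apply Lemma 8 with Maxwellian data along a sequence $\varepsilon\to0$, $1-e^2=\lambda\varepsilon$. The moments are bounded in $H^j$ and Lipschitz in time with values in $H^{j-1}$. The remainders in (2.4) tend to zero. By the Arzelà–Ascoli theorem, a subsequence converges to a classical solution of (1.3) on $[0,T]$, written in the rescaled variables. Uniqueness and persistence of regularity [14] identify it with $V^\lambda$ and give $T_\lambda>T$. In the limit we retain
$$\|V^\lambda-\bar V\|_{H^j}\le\eta,\qquad \|y^\lambda\|_{H^{j+1}}\le C/\lambda.$$

Return to the given $\varepsilon$ and $e$, and let $d=V-V^\lambda$. Lemma 7 gives $\|d\|_{H^{j-3}}\le C\delta\lambda^{a_2}$. We claim that, for $b\ge1$ and $2\le n\le j-6$,
$$\sup_t\|d\|_{H^{n+3}}\le C\delta\lambda^b\quad\Longrightarrow\quad\sup_t\|d\|_{H^n}\le C\delta\lambda^{b-1}. \tag{5.14}$$

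To prove this, subtract from (5.10)–(5.12) the corresponding equations for $V^\lambda$. By (5.2) and Lemma 6,
$$\|\mathbb A\|_{H^{j-2}}\le C\delta,\qquad \|\sigma^{-1}R_\theta\|_{H^{j-3}}\le C\lambda\delta.$$
The three equations give in turn
$$\|y-y^\lambda\|_{H^{n+2}}\le C\delta\lambda^b\int_0^T\sigma^2\,dt\le C\delta\lambda^{b-1},$$
$$\|\rho-\rho^\lambda\|_{H^{n+1}}\le C\sup_t\big(\|y-y^\lambda\|_{H^{n+2}}+\lambda^{-1}\|d\|_{H^{n+2}}\big)\le C\delta\lambda^{b-1},$$
$$\|\theta-\theta^\lambda\|_{H^{n+1}}\le C\sigma\|S-S^\lambda\|_{H^{n+1}}\le C\sigma t\,(\delta\lambda^b+\lambda\delta)\le C\delta\lambda^{b-1}.$$
Now use (5.10) again, with these improved bounds and with $\sigma^2w\cdot\nabla w$ written as $y\cdot\nabla y$. The source of the difference equation is bounded in $H^n$ by $C(\lambda^{-1}+\sigma^2)\delta\lambda^{b-1}$. Hence $\|y-y^\lambda\|_{H^n}\le C\delta\lambda^{b-2}$, and so $\|w-w^\lambda\|_{H^n}\le C\delta\lambda^{b-1}$. This proves (5.14).

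Applying (5.14) $a_2$ times gives $\|d\|_{H^N}\le C\delta$, by the choice of $j$. Then (1.7) follows as in Theorem 1. ∎

*Proof of the Main Theorem.* If $\infty\notin\mathcal I$, apply Theorem 1. Otherwise, apply Theorem 2 for $\lambda\ge\lambda_0$ and Theorem 1 to $\mathcal I\cap[0,\lambda_0]$. ∎

## 6 Appendix

*Proof of Proposition 1.* By translation and scaling, we may take $M$ to be the standard Maxwellian. Only the gain term $2Q^+(M,h)$ depends on $e$. It is the sum of two operators, one for each choice of $\tilde v$.

Let $v$ be the velocity carrying $h$, and put $\zeta=\tilde v-v$ and $\mathsf z=v_*-v$. As in Section 3, $\zeta$ is uniform on the sphere with center $s_1\mathsf z$ and radius $s_2|\mathsf z|$. Multiplied by the collision rate $|\mathsf z|$, its law is $(2\pi s_2)^{-1}$ times the Dirac mass composed with
$$\Psi=|\zeta-s_1\mathsf z|^2-s_2^2|\mathsf z|^2.$$
For $\zeta\neq0$, the set $\Sigma=\{\mathsf z:\Psi=0\}$ is a sphere or a plane, and $|\nabla_{\mathsf z}\Psi|=2s_2|\zeta|$ on it. By the coarea formula, the operator has the Carleman kernel
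$$k_e(v,\zeta)=\frac1{4\pi s_2^2|\zeta|}\int_\Sigma M(v+\mathsf z)\,dS(\mathsf z).$$

The other outgoing velocity is $v_*-\zeta$, so $M(v)M(v_*)\le M(v+\zeta)M(v_*-\zeta)$. It follows that
$$M(v_*)\sqrt{\frac{M(v)}{M(v+\zeta)}}\le\sqrt{M(v_*)M(v_*-\zeta)}=\exp(-|\zeta|^2/8)\,M(v_*-\zeta/2).$$
A sphere or plane has area at most $4\pi R^2$ inside any ball of radius $R$. So Gaussian integrals over $\Sigma$ are uniformly bounded and have uniformly small tails. The kernel $\tilde k_e=k_e\sqrt{M(v)/M(v+\zeta)}$, which represents the operator on unweighted $L^2$, therefore satisfies
$$0\le\tilde k_e(v,\zeta)\le a|\zeta|^{-1}\exp(-|\zeta|^2/8)\in L^1_\zeta\cap L^2_\zeta.$$

As $e\to1$, $\Sigma$ converges locally smoothly to the plane $\{\mathsf z\cdot\zeta=|\zeta|^2\}$. Thus $\tilde k_e\to\tilde k_1$ pointwise. On $|v|\le R$, dominated convergence gives convergence in the Hilbert–Schmidt norm. On $|v|>R$, Young's convolution inequality bounds the contribution by $aR^{-1/2}|h|_{M,\nu}^2$, uniformly in $e$. Let $e\to1$ and then $R\to\infty$. ∎

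## References

[1] R. Alonso, *Existence of global solutions to the Cauchy problem for the inelastic Boltzmann equation with near-vacuum data*, Indiana Univ. Math. J., 58 (2009).

[2] R. Alonso, E. Carneiro and I. M. Gamba, *Convolution inequalities for the Boltzmann collision operator*, Comm. Math. Phys., 298 (2010).

[3] R. Alonso, B. Lods and I. Tristani, *Fluid dynamic limit of Boltzmann equation for granular hard-spheres in a nearly elastic regime*, arXiv:2008.05173.

[4] R. E. Caflisch, *The fluid dynamic limit of the nonlinear Boltzmann equation*, Comm. Pure Appl. Math., 33 (1980).

[5] J. A. Carrillo, J. Hu, Z. Ma and T. Rey, *Recent development in kinetic theory of granular materials: analysis and numerical methods*, in Trails in Kinetic Theory, Springer, 2021.

[6] C. Cercignani, R. Illner and M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.

[7] G. Fournodavlos, I. Rodnianski and J. Speck, *Stable Big Bang formation for Einstein's equations: the complete sub-critical regime*, J. Amer. Math. Soc., 36 (2023).

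[8] I. Goldhirsch and G. Zanetti, *Clustering instability in dissipative gases*, Phys. Rev. Lett., 70 (1993).

[9] F. Golse, B. Perthame and C. Sulem, *On a boundary layer problem for the nonlinear Boltzmann equation*, Arch. Rational Mech. Anal., 103 (1988).

[10] M. P. Gualdani, S. Mischler and C. Mouhot, *Factorization of non-symmetric operators and exponential H-theorem*, Mém. Soc. Math. Fr., 153 (2017).

[11] P. K. Haff, *Grain flow as a fluid-mechanical phenomenon*, J. Fluid Mech., 134 (1983).

[12] P.-E. Jabin and T. Rey, *Hydrodynamic limit of granular gases to pressureless Euler in dimension 1*, Quart. Appl. Math., 75 (2017).

[13] T.-P. Liu, T. Yang and S.-H. Yu, *Energy method for Boltzmann equation*, Physica D, 188 (2004).

[14] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.

[15] S. Mischler and C. Mouhot, *Stability, convergence to self-similarity and elastic limit for the Boltzmann equation for inelastic hard spheres*, Comm. Math. Phys., 288 (2009).

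[16] N. Sela and I. Goldhirsch, *Hydrodynamic equations for rapid flows of smooth inelastic spheres, to Burnett order*, J. Fluid Mech., 361 (1998).

[17] W. Sun and L. Wang, *Uniform error estimate of an asymptotic preserving scheme for the Lévy-Fokker-Planck equation*, arXiv:2208.12302.

[18] G. Toscani, *Kinetic and hydrodynamic models of nearly elastic granular flows*, Monatsh. Math., 142 (2004).

[19] I. Tristani, *Boltzmann equation for granular media with thermal force in a weakly inhomogeneous setting*, J. Funct. Anal., 270 (2016).

[20] C. Villani, *Mathematics of granular materials*, J. Stat. Phys., 124 (2006).
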